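\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}\newcommand{\bH}{\mathbb H}\newcommand{\1}{\mathbf 1}
\newcommand{\g}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}\newcommand{\fs}{\mathfrak s}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}
\newcommand{\ff}{\mathfrak f}\newcommand{\fp}{\mathfrak p}\newcommand{\fz}{\mathfrak z}
\newcommand{\fsl}{\mathfrak{sl}}\newcommand{\gl}{\mathfrak{gl}}
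\newcommand{\fsp}{\mathfrak{sp}}\newcommand{\su}{\mathfrak{su}}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}\newcommand{\dd}{{\tt d}}\newcommand{\sa}{\mathrm{sa}}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spin}{spin}\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\U}{U}\DeclareMathOperator{\im}{im}

\begin{document}

\title{The Structure of Bounded Unitary Representations of Infinite Dimensional Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the structure of the bounded unitary factor representations of arbitrary connected Lie groups. The underlying result is a classification of the weakly closed Lie algebras of skew-hermitian operators that generate a factor. Modulo scalars, such a Lie algebra is an $\ell^1$-sum of minimal ideals of three kinds: compact simple Lie algebras, classical Lie algebras of trace class operators, and unitary Lie algebras of real von Neumann factors. These ideals act by highest weight, spinor and tensor representations, respectively. No grading, root decomposition, spectral gap or separability is assumed. The proof constructs $\fsl_2$-triples in the weak closure and studies the JBW-algebras attached to them.
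\end{abstract}

\section*{Introduction}

A unitary representation $\pi\colon G\to\U(\cH)$ of a Lie group is {\it bounded} if it is smooth for the operator norm. For a Banach--Lie group this is the same as norm continuity. Bounded representations are the raw material of Neeb's program to classify semibounded ones. By \cite{Ne13}, an irreducible semibounded representation of a Banach--Lie group is holomorphically induced from a bounded representation of the centralizer of an element $d\in\g$, provided that $d$ is elliptic, lies in the open cone of semiboundedness, and $0$ is isolated in $\Spec(\ad d)$. However, the bounded representations have been determined only for special groups (see the survey \cite{Ne17}), and a general Lie algebra need not contain any non-central element with such a spectral gap.

In finite dimensions, Cartan--Weyl theory describes the bounded representations of all connected groups at once. Modulo scalars, the image of $\g$ in an irreducible one is a sum of compact simple Lie algebras, acting on a tensor product of highest weight modules. Our purpose is to prove the corresponding theorem in arbitrary dimension. The required structure may be invisible in $\g$, but it is always present in the weak closure of $\dd\pi(\g)$. Here and below, ``weak'' refers to the $\sigma$-weak operator topology.

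A {\it real factor} is a weakly closed unital $*$-algebra $R$ of operators on a real Hilbert space whose central selfadjoint elements are scalar. Complex factors are included. By a representation of $R$ we mean a real linear, unital, weakly continuous $*$-homomorphism $R\to B(\cH)$. We call the following Banach--Lie algebras $\fs$ {\it models}, and we specify in each case the {\it standard representations} of $\fs^0:=\overline{[\fs,\fs]}$.
\begin{description}
\item[\rm(C)] $\fs$ is a compact simple Lie algebra. The standard representations are the multiples of irreducible ones.
\item[\rm(T)] $\fs=\fu_1(\cK)$ consists of the skew-hermitian trace class operators on an infinite dimensional Hilbert space $\cK$ over $\K\in\{\R,\C,\bH\}$. Let $\Cl(\cK)$ be the Clifford $C^*$-algebra of the underlying real Hilbert space, and $\spin\colon\fs\to\Cl(\cK)$ the usual embedding by quadratic elements. The standard representations are the subrepresentations of $x\mapsto\sum_{i=1}^m\rho_i(\spin x)$, where the $\rho_i$ are commuting, not necessarily unital, $*$-representations of $\Cl(\cK)$.
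\item[\rm(W)] $\fs=\fu(R)=\{x\in R\colon x^*=-x\}$ for an infinite dimensional real factor $R$. The standard representations are the subrepresentations of $x\mapsto\sum_{i=1}^m\rho_i(x)$, where the $\rho_i$ are commuting representations of $R$.
\end{description}

\begin{thmA}
Let $\fk\subseteq\fu(\cH)$ be a weakly closed real Lie algebra which contains $i\1$ and generates a factor. Let $(\fk_j)$ be the family of those weakly closed ideals of $\fk$ that are minimal with the property of strictly containing $i\R\1$.
\begin{description}
\item[\rm(i)] The $\fk_j$ generate pairwise commuting factors. Summation is an isometric isomorphism from the $\ell^1$-direct sum of the $\fk_j/i\R\1$ onto $\fk/i\R\1$.
\item[\rm(ii)] For each $j$ there are a model $\fs_j$ and a standard representation $\lambda_j$ of $\fs_j^0$ on $\cH$ such that $\fk_j$ is the weak closure of $\lambda_j(\fs_j^0)+i\R\1$. Moreover, $\lambda_j$ extends, modulo centers, to an isomorphism of Banach--Lie algebras
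\[ \Lambda_j\colon\fs_j/\fz(\fs_j)\to\fk_j/i\R\1. \]
\end{description}
\end{thmA}

\begin{corB}
Let $(\pi,\cH)$ be a bounded factor representation, for instance an irreducible one, of a connected Lie group $G$. Then there are models $\fs_j$, pairwise commuting standard factor representations $\lambda_j$ on $\cH$ with extensions $\Lambda_j$ as above, and continuous homomorphisms $\varphi_j\colon\g\to\fs_j/\fz(\fs_j)$ such that
\[ \dd\pi(x)+i\R\1=\sum\nolimits_j\Lambda_j(\varphi_j(x))\quad\mbox{ for }\quad x\in\g. \]
The series converges absolutely, and $\Lambda_j\circ\varphi_j$ has weakly dense range in $\fk_j/i\R\1$.
\end{corB}

Thus every bounded factor representation is built from three classical constructions. All models occur, in any combination (Example~\ref{ex:all}). What remains unspecified is associative data, namely factors and representations of operator algebras, together with the homomorphisms $\varphi_j$, which depend on the given group.

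In Section~\ref{sec:1} we show that every non-abelian weakly closed Lie algebra contains a {\it tripotent}, an $\fsl_2$-triple defining a $5$-grading. It is obtained by a functional calculus at the upper edge of the spectrum of an inner derivation, and it carries a JBW-algebra. Section~\ref{sec:2} deals with tripotents whose grading has no odd part. For these we identify the representation on the top eigenspace, and an infinitesimal form of the uniqueness of holomorphic induction then identifies the whole representation. Section~\ref{sec:3} covers the case where some tripotent has a one-dimensional Jordan algebra. In Section~\ref{sec:4} we prove that otherwise a suitable tripotent can be enlarged until the odd part disappears. The pieces are assembled in Section~\ref{sec:5}.

Earlier classification results concern particular groups. Kirillov and Olshanski determined the representations of the groups of unitary operators in $\1+K(\cH)$ (\cite{Ki73}, \cite{Ol78}). Neeb treated the Schatten class groups and found the contrast between $p=1$ and $p>1$ that reappears in Lemma~\ref{lem:norm} (\cite{Ne98}). Current groups are treated in \cite{NS11} and \cite{JN15}. For unitary groups of $C^*$-algebras, tensor representations as in (W) were constructed and analyzed by Belti\c{t}\u{a} and Neeb (\cite{BN12}, \cite{BN16}). On the structural side, the closest result known to us is Schue's classification of $L^*$-algebras, which presupposes an invariant Hilbert norm and which we use in Section~\ref{sec:3}.

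Passing from ad-nilpotent elements to Jordan systems is an idea from the algebraic theory (\cite{Be77}, \cite{Ze84}, \cite{FGG07}), and Banach--Lie algebras with extremal elements are studied in \cite{FL11}. The functional calculus in Section~\ref{sec:1} is modeled on that of JB$^*$-triples (cf.\ \cite{Up85}), and Proposition~\ref{prop:jbw} is a relative of Youngson's Vidav theorem \cite{Yo78}. The computations with matrix indices in Section~\ref{sec:4} are in the spirit of the coordinatization of root graded Lie algebras \cite{ABG02}. \\

{\bf Notation:} Throughout, $\fk\subseteq\fu(\cH)$ is a weakly closed real Lie algebra and $\fl:=\fk+i\fk\subseteq B(\cH)$. We write $\fz_\fk(\fb)$ for the centralizer of $\fb$ in $\fk$ and $\|\cdot\|$ for the operator norm on $\cH$. The matrix units of $M_n(\R)$ are $E_{ij}$, and $E\in M_2(\C)$ is the upper triangular nilpotent one. We consider $\bH=\R\1+\su(2)$ as a subalgebra of $M_2(\C)$. An operator $D$ on a complex Banach space is {\it hermitian} if all $e^{itD}$, $t\in\R$, are isometries. Then its norm is its spectral radius, and its numerical range is the convex hull of its spectrum (\cite{BD73}). For $d=d^*$, the operator $\ad d$ is hermitian on every closed subspace of $B(\cH)$ that it preserves.

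\tableofcontents

\section{Tripotents in weakly closed Lie algebras}\label{sec:1}

\subsection{Existence of tripotents}

For $a,b,c\in\fl$ we put $\{a,b,c\}:=\frac12[[a,b^*],c]$. By the Jacobi identity, every abelian subspace closed under this product is a hermitian Jordan triple system. For the elementary theory of such systems we refer to \cite{Lo77} and \cite{Up85}.

\begin{defn}
An element $e\in\fl$ is a {\it tripotent} if $\{e,e,e\}=e$ and $(\ad e)^3\fl=\{0\}$. If $e\neq0$, then $e$, $h_e:=[e,e^*]$ and $e^*$ span a copy $\fsl_2(e)$ of $\fsl_2(\C)$, whose compact form integrates to a norm continuous representation of $\mathrm{SU}(2)$. Hence the spectrum of $h_e$ is a finite symmetric subset of $\Z$, and the second condition is equivalent to $\|\ad h_e|_\fl\|\le2$. We write
\[ \fl=\fl_{-2}(e)\oplus\fl_{-1}(e)\oplus\fl_0(e)\oplus\fl_1(e)\oplus\fl_2(e) \]
for the eigenspace decomposition of $\ad h_e$. We put $J(e):=\fl_2(e)=(\ad e)^2\fl$, and denote by $\fm(e)$ the Lie algebra generated by $J(e)$ and $J(e)^*$. We call $e\ne0$ {\it extremal} if $J(e)=\C e$.
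\end{defn}

\begin{lem}\label{lem:nil}
If $x\in B(\cH)$ is nilpotent and $[[x,x^*],x]=-cx$ with $c\ge0$, then $x=0$.
\end{lem}

\begin{proof}
Let $h:=[x,x^*]$, so that $hx=x(h-c)$. Suppose that $x^m=0\ne x^{m-1}$ with $m\ge2$. From
\[ 0=[x^m,x^*]=mx^{m-1}\big(h-c(m-1)/2\big) \]
we get $hx^{m-1}=-\frac{c(m-1)}2x^{m-1}$. Each $v\in\im(x^{m-1})$ satisfies $xv=0$, hence $\|x^*v\|^2=\langle hv,v\rangle\le0$. Therefore $v\in\im(x)\cap\ker(x^*)=\{0\}$, a contradiction.
\end{proof}

\begin{thm}\label{thm:exist}
If $\fk$ is not abelian, then $\fl$ contains a non-zero tripotent.
\end{thm}

\begin{proof}
{\bf Step 1:} Choose $d=d^*\in\fl$ with $r:=\|\ad d|_\fl\|>0$. The spectrum of $\ad d$ is symmetric because $\fl^*=\fl$, so it contains $r$. The Arveson spectral subspaces $\fl(S)$ of the group $e^{it\ad d}$ are weakly closed, and spectra add under products and brackets (\cite[App.~A]{Ne13}). Pick $0\neq y\in\fl([\frac78r,r])$ and put $T:=\fl([\frac34r,r])$. Then $T$ is abelian, consists of nilpotent operators, and satisfies $(\ad T)^3\fl=\{0\}$. It contains $B:=\C y+(\ad y)^2\fl$.

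We recall Benkart's observation that $[B,[B,\fl]]\subseteq B$ (\cite{Be77}). For $Y=\ad y$ and $X=\ad x$ on $\fl$, the relation $\ad(Y^3x)=0$ gives $Y^2XY=YXY^2$, hence $Y^2XY^2=0$. With $\ad(Y^2x)=Y^2X-2YXY+XY^2$ it follows that a product of two operators in $\ad B$ has its range in $Y^2\fl$. Thus $B$ is a Jordan triple system.

{\bf Step 2:} Let $D:=\frac12\ad[y,y^*]$, acting on the norm closed span of the odd powers $D^my$ of $y$. For a polynomial $f(t)$ put $y_f:=f(D)y$. Power associativity of Jordan triple systems means that
\begin{equation}\label{eq:power}
\{y_{f_1},y_{f_2},y_{f_3}\}=y_{tf_1\overline{f_2}f_3}.
\end{equation}
If $f$ is real, then the selfadjoint element $[y_f,y^*]+[y,y_f^*]$ acts as $4Df(D)$. Hence every real polynomial in $D$ is hermitian, and so $\|y_f\|\le\|y\|\max_{\Spec(D)}|f|$ for real $f$.

For each weakly continuous functional $\omega$, the map $f\mapsto\omega(y_f)$ is therefore given by a measure on $\Spec(D)\subseteq\R$. This defines $y_f\in T$ for all bounded Borel functions $f$. The triple product is separately weakly continuous, so \eqref{eq:power} persists.

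{\bf Step 3:} For $\delta>0$ let $e_\pm:=y_{f_\pm}$, where $f_\pm(t)=|t|^{-1/2}$ for $\pm t\ge\delta$ and $f_\pm(t)=0$ otherwise. Let $e_0$ correspond to the indicator function of $\{0\}$. Then $\{e_\pm,e_\pm,e_\pm\}=\pm e_\pm$ and $\{e_0,e_0,e_0\}=0$, so $e_-=e_0=0$ by Lemma~\ref{lem:nil}. As $y$ is the weak limit of $\{e_+,e_+,y\}-\{e_-,e_-,y\}+e_0$ for $\delta\to0$, the tripotent $e_+$ is non-zero for small $\delta$.
\end{proof}

\subsection{The Jordan algebra of a tripotent}

Let $e\neq0$ be a tripotent. Then $J=J(e)$ is a Jordan $*$-algebra with unit $e$, product $a\circ b=L_ab:=\{a,e,b\}$ and involution $a^\sharp:=\{e,a,e\}$. We put
\[ A(e):=\{a\in J\colon a^\sharp=a\}\quad\mbox{ and }\quad\ell(a):=[a,e^*]. \]
In a three-dimensional $\fsl_2(e)$-module one finds $\ell(a)^*=\ell(a^\sharp)$. Clearly $\ad\ell(a)|_J=2L_a$. Hence $b^*=\frac12[e^*,\ell(b^\sharp)]$, and the Jacobi identity yields
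\begin{equation}\label{eq:ell}
[a,b^*]=\ell(a\circ b^\sharp)+\tfrac12[\ell(a),\ell(b^\sharp)]\quad\mbox{ for }\quad a,b\in J.
\end{equation}

\begin{prop}\label{prop:jbw}
With the norm $|a|:=\|L_a\|$, the space $A=A(e)$ is a JBW-algebra whose weak-$*$-topology is the weak topology.
\end{prop}

\begin{proof}
For $a\in A$ the operator $L_a$ on $J$ is hermitian, and $a=L_ae$ shows that $|\cdot|$ is equivalent to $\|\cdot\|$. Call $a$ positive if the numerical range of $L_a$ lies in $[0,\infty[$. Then $A$ is a complete order unit space with order unit $e$ and norm $|\cdot|$. By \cite[3.1.6]{HS84}, it is a JB-algebra if $|a|\le1$ implies $\Spec(L_{a^2})\subseteq[0,1]$.

In any Jordan algebra the operators $L_{a^m}$ commute and satisfy
\[ L_{a^{m+2}}=2L_aL_{a^{m+1}}-U_aL_{a^m},\quad\mbox{ where }\quad U_a=2L_a^2-L_{a^2}. \]
Let $\chi$ be a character of a maximal commutative subalgebra of $B(J)$ containing them, and let $\alpha,\beta$ be the roots of $t^2-2\chi(L_a)t+\chi(U_a)$. Then $2\chi(L_{a^m})=\alpha^m+\beta^m$ and $\alpha+\beta\in\R$. For $|a|\le1$, the elements $\exp(ita)=e^{itL_a}e$, $t\in\R$, and $a^m=L_a^me$ form a bounded subset of $J$. So $e^{it\alpha}+e^{it\beta}$ is bounded, which forces $\alpha,\beta\in\R$. Likewise $\alpha^{2m}+\beta^{2m}$ is bounded, which forces $|\alpha|,|\beta|\le1$. Thus $\chi(L_{a^2})\in[0,1]$.

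Finally, $A$ is weakly closed, and so is its unit ball for $|\cdot|$, because the maps $a\mapsto L_ab$ are weakly continuous. Hence $A$ is a dual Banach space, i.e., a JBW-algebra (\cite[4.4.16]{HS84}).
\end{proof}

\begin{rem}\label{rem:weights}
(a) Let $e=e_1+\dots+e_n$ with non-zero orthogonal idempotents $e_i\in A(e)$. They are tripotents, and we write $h_i:=h_{e_i}$. For $i\ne j$ we have $[e_i,e_j]=[h_i,e_j]=0$, so the $\fsl_2(e_i)$ commute and $h_e=\sum_ih_i$. The joint eigenvalues $\mu=\sum_i\mu_i\eps_i\in\Z^n$ of the $h_i$ are called {\it weights}. On $\cH$ and on $\fl$, the set of weights is invariant under sign changes. Therefore $|\mu|:=\sum_i|\mu_i|$ satisfies
\begin{equation}\label{eq:weights}
|\mu|\le\|h_e\|\ \mbox{ on }\cH\quad\mbox{ and }\quad|\mu|\le2\ \mbox{ on }\fl.
\end{equation}
In particular $\|h_i\|\le\|h_e\|$, the space $J(e_i)=\fl_{2\eps_i}$ is the Peirce subalgebra $U_{e_i}J(e)$, and the $\fm(e_i)$ commute pairwise.

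(b) We write $p\le e$ if $p$ is an idempotent of $A(e)$. By (a), this is a partial order. If $e,f$ are tripotents, $\fsl_2(e)$ commutes with $\fsl_2(f)$, and $\|\ad(h_e+h_f)|_\fl\|\le2$, then $e+f$ is a tripotent and $e\le e+f$.
\end{rem}

\begin{lem}\label{lem:odd}
There is a constant $C=C(e)$ with $\|x\|^2\le C\|[x,[e,x^*]]\|$ for all $x\in\fl_1(e)$.
\end{lem}

\begin{proof}
Put $y:=[e,x^*]\in\fl_1(e)$. Then $[e^*,y]=x^*$ and $[e^*,x]=-y^*$, so that $[e^*,[x,y]]=[x,x^*]+[y,y^*]$. With $\beta:=2\|e\|\|[x,y]\|$ we obtain
\[ xx^*+yy^*\le x^*x+y^*y+\beta\1. \]
Let $c_m$ be the norm of $x^*x+y^*y$ on the $m$-eigenspace of $h_e$. Both $x$ and $y$ raise eigenvalues by $1$. Hence $c_m=0$ for $m=\|h_e\|$, and $c_{m-1}\le2(c_m+\beta)$. The assertion follows from $\|x\|^2\le\max_mc_m$.
\end{proof}

\subsection{Factorial Lie algebras}

We call $\fk$ {\it factorial} if $i\1\in\fk$ and the bicommutant $\fk''$ is a factor.

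\begin{lem}\label{lem:factor}
{\rm(a)} If $\fk$ is factorial, then $\fb''$ is a factor for every ideal $\fb$ of $\fk$. In particular, the center of $\fb$ consists of scalars.

{\rm(b)} If $M$ is a factor and $x\in M$, $y\in M'$ are selfadjoint, then
\[ \max\Spec(x+y)=\max\Spec(x)+\max\Spec(y). \]
\end{lem}

\begin{proof}
(a) For $x\in\fk$, the automorphisms $e^{t\ad x}$ preserve $\fb''$ and its center. Bounded derivations of commutative $C^*$-algebras vanish, so this center lies in $\fk'\cap\fk''=\C\1$.

(b) The product of a non-zero projection in $M$ and a non-zero projection in $M'$ is non-zero. Apply this to spectral projections of $x$ and $y$.
\end{proof}

\begin{defn}
A {\it block} of a factorial Lie algebra $\fk$ is a weakly closed ideal $\fb$ strictly containing $i\R\1$ with the following three properties: $\fk=\fb+\fz_\fk(\fb)$; no weakly closed ideal lies strictly between $i\R\1$ and $\fb$; and $\fb$ has the form described in Theorem~A(ii).
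\end{defn}

The next three sections show that every non-abelian factorial Lie algebra has a block.

\section{Even gradings and tensor representations}\label{sec:2}

\subsection{Real factors}

We write $R_\sa$ for the Jordan algebra of selfadjoint elements of a real factor $R$. The following known facts will be used.
\begin{description}
\item[\rm(R1)] A JBW-factor without minimal idempotents is isomorphic to $R_\sa$ for a real factor $R$ without minimal projections (\cite[Chs.~5, 7]{HS84}).
\item[\rm(R2)] If $R$ has no minimal projections, then neither has $\bH\otimes R$, and every projection of $R$ is a sum of two equivalent ones. If $R$ is infinite dimensional and $n$ is a power of $2$, then $R\cong M_n(R_1)$ for an infinite dimensional real factor $R_1$. Representations of real factors are faithful and have weakly closed range (cf.\ \cite{Li03}).
\item[\rm(R3)] If $R$ is infinite dimensional, then $R_\sa$ generates $R$ as an algebra. Every weakly continuous unital Jordan homomorphism $R_\sa\to B(\cV)_\sa$ extends to a representation of $R$. This is the Jacobson--Rickart Theorem \cite{JR52} for $R=M_4(R_1)$. The extension is weakly continuous because $E_{ij}\otimes x=E_{i1}(E_{12}\otimes x+E_{21}\otimes x^*)E_{2j}$.
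\item[\rm(R4)] If $R$ is infinite dimensional, then every derivation of $R_\sa$ is a finite sum of commutators $[L_a,L_b]$. This is Upmeier's theorem on reversible JW-algebras (\cite{Up80}).
\end{description}

\begin{rem}\label{rem:sp}
Suppose that $A(e)=R_\sa$ with $R=M_n(R_1)$, and put $e_i:=E_{ii}$. The complex symmetric $(n\times n)$-matrices in $J(e)$ and their adjoints generate a finite dimensional, perfect, $*$-invariant Lie algebra. It is semisimple, hence equal to their Kantor--Koecher--Tits algebra $\fsp_{2n}(\C)$. Its degree $0$ part $\gl_n(\C)$ contains $h_i$ as $E_{ii}$ and acts on $J(e)$ by $X.a=Xa+aX^\top$. The compact form integrates to a representation of $\mathrm{Sp}(n)\supseteq\U(n)$ on $\cH$ which normalizes $\fl$.
\end{rem}

\begin{lem}\label{lem:natural}
Let $q$ be a tripotent with $A(q)=R_\sa$ for an infinite dimensional real factor $R$. Let $\cV=\cV_1\oplus\cV_0\oplus\cV_{-1}$ be a closed $\fm(q)$-invariant subspace of $\cH$ with $h_q=j$ on $\cV_j$ and $\cV_1\ne\{0\}$. Use $q$ to identify $\cV_1\oplus\cV_{-1}$ with $\C^2\otimes\cV_1$. Then there is a representation $\rho$ of $R$ on $\cV_1$ such that each $a\in A(q)$ acts on $\cV$ as $(E\otimes\rho(a))\oplus0$.

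In particular, $[a,q^*]|_{\cV_1}=\rho(a)$. The real associative algebra generated by $\fm(q)\cap\fk$ on $\C^2\otimes\cV_1$ is $\bH\otimes\rho(R)$.
\end{lem}

\begin{proof}
Elements of $J(q)$ raise the eigenvalue of $h_q$ by $2$, and $q\colon\cV_{-1}\to\cV_1$ is unitary. So $a$ acts as $E\otimes\rho(a)$, where $\rho(q)=\1$ and $\rho$ maps $\{a,b,c\}$ to $\frac12(\rho(a)\rho(b)^*\rho(c)+\rho(c)\rho(b)^*\rho(a))$. Thus $\rho$ is a unital Jordan $*$-homomorphism, and it extends to $R$ by (R3).

The Lie algebra $\fm(q)\cap\fk$ is generated by the elements $za-\overline za^*$ with $z\in\C$ and $a\in A(q)$. They act as $(zE-\overline zE^*)\otimes\rho(a)$. By (R3), these operators generate $\bH\otimes\rho(R)$.
\end{proof}

\subsection{Identifying the representation}

\begin{thm}\label{thm:graded}
Let $\fk$ be factorial and let $e$ be a tripotent with $\fl_1(e)=\{0\}$ and $A(e)=R_\sa$ for an infinite dimensional real factor $R$. Then $\fb:=(\fm(e)\cap\fk)+i\R\1$ is a block with model $\fs=\fu(\bH\otimes R)$.
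\end{thm}

\begin{proof}
We abbreviate $J=J(e)$, $A=A(e)$ and $\fm=\fm(e)$.

{\bf Step 1: Splitting.} Since $\fl=J^*\oplus\fl_0(e)\oplus J$, the subalgebra $\fm$ is an ideal. Modulo $\fm\cap\fk$, any $z\in\fk$ commutes with $\fsl_2(e)$, and then $\ad z$ is a derivation of $A$. By (R4), it agrees on $J$ with the action of a sum of elements $[\ell(a),\ell(b)]\in\fm\cap\fk$, $a,b\in A$. Hence
\begin{equation}\label{eq:split}
\fk=(\fm\cap\fk)+\fz_\fk(\fm).
\end{equation}
By Lemma~\ref{lem:factor}(a), the weak closure of $\fb$ meets $\fz_\fk(\fm)$ only in scalars. So $\fb$ is weakly closed.

Let $\fn$ be a weakly closed ideal of $\fb$. Then $\fn_\C\cap J$ is a weakly closed Jordan $*$-ideal, hence equal to $J$ or $\{0\}$. In the first case $\fn_\C\supseteq\fm$. In the second case $\fn_\C\subseteq\fl_0(e)$ commutes with $J$ and $J^*$, so it consists of scalars.

{\bf Step 2: The top eigenspace.} Let $k:=\|h_e\|$ and let $V$ be the $k$-eigenspace of $h_e$ in $\cH$. Write $R=M_n(R_1)$ with $n\ge\max(k,3)$, and put $A_1:=(R_1)_\sa$. By \eqref{eq:weights}, the weights of $V$ are non-negative with $|\mu|=k$. So $V$ is a polynomial representation of $\U(n)$ of degree $k$.

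Let $\cW\subseteq V$ be the weight space for $\eps_1+\dots+\eps_k$. The permutation matrices $S_k\subseteq\U(n)$ act on it. By Schur--Weyl duality there is a unitary $\U(n)$-equivalence
\begin{equation}\label{eq:schur}
V\cong\big((\C^n)^{\otimes k}\otimes\cW\big)^{S_k},
\end{equation}
which maps $w\in\cW$ to $(k!)^{-1/2}\sum_{s\in S_k}s(\delta_1\otimes\dots\otimes\delta_k)\otimes sw$. Here $(\delta_i)$ is the standard basis of $\C^n$.

For $i\le k$, consider the subspace of $\cH$ on which $h_j=1$ for all $j\le k$ with $j\ne i$. It is $\fm(e_i)$-invariant. By \eqref{eq:weights} we have $\|h_i\|\le1$ on it, and the $1$-eigenspace of $h_i$ is $\cW$. Lemma~\ref{lem:natural} provides representations $\rho_i$ of $R_1$ on $\cW$ with
\[ \rho_i(a)=\ell(E_{ii}\otimes a)|_\cW\quad\mbox{ for }\quad a\in A_1. \]
They commute, and $s\rho_i(a)s^{-1}=\rho_{s(i)}(a)$ for $s\in S_k$. We define commuting representations of $R$ on $(\C^n)^{\otimes k}\otimes\cW$ by $\widehat\rho_i(X\otimes a):=X^{(i)}\otimes\rho_i(a)$, where $X^{(i)}$ acts on the $i$th tensor factor. The operators $\ell'(a):=\sum_i\widehat\rho_i(a)$ commute with $S_k$, so they act on $V$ via \eqref{eq:schur}.

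{\bf Step 3: $\ell(a)=\ell'(a)$ on $V$ for $a\in A$.} This holds for real symmetric matrices by construction. Next let $a=E_{11}\otimes a_1$ with $a_1\in A_1$, and put $\Delta:=\ell(a)|_V-\ell'(a)$. Both terms commute with $E_{11}$ and with the subalgebra $\gl_{n-1}(\C)$ belonging to the indices $2,\dots,n$. Both are annihilated by $(\ad E_{1j})^2$ for $j\ge2$; for $\ell(a)$ this follows from \eqref{eq:weights}. We show by induction on $\mu_1$ that $\Delta$ vanishes on each weight space $V_\mu$.

If $\mu_1=0$, then $V_\mu$ is annihilated by $e_1$, hence by $e_1^*$, and also by $a$. So $\ell(a)=[a,e_1^*]$ vanishes on $V_\mu$, and so does $\ell'(a)$.

On $\cW$ both terms equal $\rho_1(a_1)$. The sum of the $V_\mu$ with $\mu_1=1$ is a polynomial $\gl_{n-1}(\C)$-module of degree $k-1\le n-1$. It is therefore generated by $\cW$, and $\Delta$ vanishes on it.

If $\mu_1\ge2$, choose $j\ge2$ with $\mu_j=0$. Then $V_\mu=E_{1j}^2V_{\mu-2\eps_1+2\eps_j}$ by $\fsl_2$-theory. The relation $\Delta E_{1j}^2=2E_{1j}\Delta E_{1j}-E_{1j}^2\Delta$ now completes the induction.

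Let $A_0\subseteq A$ be the subspace on which $\ell$ and $\ell'$ agree, and write $[\cdot,\cdot]_R$ for the commutator in $R$. Both maps satisfy $[[\ell(a),\ell(b)],\ell(c)]=\ell([[a,b]_R,c]_R)$. For $\ell$ this holds because $[\ell(a),\ell(b)]$ commutes with $e^*$ and acts on $J$ as $4[L_a,L_b]$. Hence $A_0+[A_0,A_0]_R$ is a Lie subalgebra of $R$ with selfadjoint part $A_0$. It contains $M_n(\R)$ and $E_{11}\otimes A_1$, and therefore all $E_{ij}\otimes A_1$. Since $n\ge3$ and $A_1$ generates $R_1$, it also contains $E_{ij}\otimes R_1$ for $i\ne j$. Thus $A_0=A$.

{\bf Step 4: Induction from $V$.} On $\widetilde\cH:=(\C^2)^{\otimes k}\otimes(\C^n)^{\otimes k}\otimes\cW$ we have the commuting representations $\widetilde\rho_i(u\otimes x):=u^{(i)}\otimes\widehat\rho_i(x)$ of $\bH\otimes R$. Let $\Sigma$ be the complex linear extension of $\sum_i\widetilde\rho_i$ to
\[ \fs_\C=(\fsl_2(\C)\otimes J)\oplus(\1\otimes\fu(R)_\C). \]
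This Lie algebra has the tripotent $E\otimes\1$, with Jordan algebra $E\otimes J$. Put $\widetilde a:=\Sigma(E\otimes a)$ and embed $V$ in $\widetilde\cH$ as $\delta_1^{\otimes k}\otimes V$. The operators $a\in J$ on $\cH$ satisfy
\[ aV=\{0\},\qquad[[a,b^*],c^*]=-2\{b,a,c\}^*, \]
and the operators $\widetilde a$ satisfy the same relations. By \eqref{eq:ell} and Step 3, $[a,b^*]$ and $[\widetilde a,\widetilde b^*]$ agree on $V$.

These relations express $ab_1^*\cdots b_m^*v$, for $v\in V$, as a sum of vectors $c_1^*\cdots c_{m-1}^*v'$, by the same formula in both spaces. By induction on $m$, the assignment
\[ b_1^*\cdots b_m^*v\mapsto\widetilde b_1^*\cdots\widetilde b_m^*v \]
is isometric, and it intertwines $a,a^*$ with $\widetilde a,\widetilde a^*$. The closure of its domain is invariant under the factor $\fb''$. It is also invariant under $\fb'$, because $V$ is. So it is all of $\cH$, and we may identify $\cH$ with a subspace of $\widetilde\cH$.

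{\bf Step 5: The isomorphism.} Let $\widetilde\fm\subseteq\fs_\C$ be generated by $E\otimes J$ and $E^*\otimes J$. The proof of \eqref{eq:split} applies to $\fs$ and gives $\fs=(\widetilde\fm\cap\fs)+\fz(\fs)$. As $\widetilde\fm$ is perfect, $\widetilde\fm\cap\fs=[\fs,\fs]$. Therefore $\lambda:=\Sigma|_\cH$ is a standard representation of $\fs^0$, and it maps $\widetilde\fm$ onto $\fm$.

The ideal $\widetilde\fm\cap\lambda^{-1}(\C\1)$ meets $E\otimes J$ and $E^*\otimes J$ trivially, so it is central. Conversely, central elements are mapped to scalars by Lemma~\ref{lem:factor}(a). Hence $\lambda$ induces a bijection $\fs/\fz(\fs)\to\fb/i\R\1$. It is a topological isomorphism by the Open Mapping Theorem.
\end{proof}

\section{Extremal tripotents}\label{sec:3}

In this section $\fk$ is factorial and $p\in\fl$ is an extremal tripotent. Let $F$ be the ideal of $\fl$ generated algebraically by $p$. It contains $p^*$, so that $F=\ff_\C$ for $\ff:=F\cap\fk$. For a Hilbert space $\cK$ over $\K$, let $\ff(\cK)$ be the Lie algebra of skew-hermitian operators of finite rank, of trace zero if $\K=\C$. It is simple if $\dim\cK=\infty$.

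An element $y$ of a complex Lie algebra $F$ is extremal if $[y,[y,F]]\subseteq\C y$. A Lie algebra generated by finitely many extremal elements is finite dimensional (\cite[Thm.~4.1]{CSUW01}, based on work of Zelmanov and Kostrikin). The non-zero extremal elements of a finite dimensional simple complex Lie algebra are the long root vectors (\cite[Prop.~3.3]{CSUW01}).

A Hilbert--Lie algebra is a real Hilbert space with a continuous Lie bracket for which all $\ad x$ are skew-symmetric. If its commutator algebra is dense, it is an orthogonal sum of simple ideals. The infinite dimensional simple ones are the algebras $\fu_2(\cK)$ of skew-hermitian Hilbert--Schmidt operators (\cite{Sc60}, and \cite{CGM90} for the inseparable case).

\begin{prop}\label{prop:finitary}
The Lie algebra $\ff$ is compact simple or isomorphic to $\ff(\cK)$ with $\dim\cK=\infty$.
\end{prop}

\begin{proof}
{\bf Step 1: $F$ is spanned by extremal tripotents.} Let $\Gamma$ be the group generated by the automorphisms $e^{\ad x}$, where $x\in\fl$ is ad-nilpotent on $\fl$. The span of $\Gamma p$ lies in $F$. It contains $[x,p]$ for $x\in\fl_j(p)$: for $j\ge0$ we have $[x,p]\in\C p$, and for $j<0$ the curve $e^{t\ad x}p$ is polynomial. By $\Gamma$-invariance this span is an ideal, hence equal to $F$.

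Each $y\in\Gamma p$ is a nilpotent operator and extremal in $\fl$. So $\{y,y,y\}=cy$, where $c$ is real as an eigenvalue of a hermitian operator. Lemma~\ref{lem:nil} gives $c>0$, so $y$ is a multiple of an extremal tripotent.

{\bf Step 2: A Hilbert norm.} By Step 1, $F$ is the directed union of the finite dimensional subalgebras $F_\alpha$ generated by finitely many $\fsl_2(q)$, with $q\in F$ an extremal tripotent. They are perfect and $*$-invariant, hence semisimple. Each generator $q$ is a long root vector in one simple ideal of $F_\alpha$, and each simple ideal contains a generator.

Normalize the invariant form $\kappa$ on every simple ideal so that long roots have squared length $2$. This is equivalent to $\kappa(q,q^*)=1$ for the generators, so the forms on the $F_\alpha$ are compatible. We obtain an invariant inner product on $\ff$ with $\|x\|_2^2=\kappa(x,x^*)$. Roots have length at most $\sqrt2$, so $\|[x,y]\|_2\le\sqrt2\|x\|_2\|y\|_2$ on $\ff$. The completion $\widehat\ff$ is thus a Hilbert--Lie algebra with dense commutator algebra.

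Since $p$ is extremal in $\widehat F:=\widehat\ff_\C$, it lies in one of the simple ideals. The ideal of $F$ generated by $p$ is perfect, hence an ideal of $\fl$, hence equal to $F$. Therefore $\widehat\ff$ is simple. If it is finite dimensional, we are done. Otherwise we identify it with $\fu_2(\cK)$.

{\bf Step 3: $\ff=\ff(\cK)$.} A copy of $\su(2)$ consisting of compact operators consists of traceless operators of finite rank. So $\ff\subseteq\ff(\cK)$ by Step 1.

Let $q\in F$ be an extremal tripotent and $x\in\fl_1(q)$, so that $x=[h_q,x]\in F$. Pairing with $q^*$ gives
\[ [x,[q,x^*]]=-\|x\|_2^2\,q. \]
By Lemma~\ref{lem:odd}, the norms $\|\cdot\|$ and $\|\cdot\|_2$ are equivalent on $\fl_1(q)$. This space is therefore closed in $\widehat F$. Decomposing $\widehat F$ under $\ad h_q$ now shows that $[q,\widehat F]\subseteq\fl_1(q)+\fsl_2(q)\subseteq F$. By Step 1, $\ff$ is an ideal of $\fu_2(\cK)$. It is thus a non-zero ideal of the simple Lie algebra $\ff(\cK)$.
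\end{proof}

Now assume that $\ff=\ff(\cK)$. Let $V$ run through the subspaces of $\cK$ of finite even dimension at least $6$. Then $\ff$ is the directed union of the compact simple algebras $\ff(V)$. Let $K_V\subseteq\U(\cH)$ be the compact group generated by $\ff(V)$. Elements of $\ff$ that are unitarily equivalent on $\cK$ are conjugate under some $K_V$, so they have the same norm on $\cH$.

\begin{lem}\label{lem:norm}
On $\ff$, the norm $\|\cdot\|$ is equivalent either to the operator norm or to the trace norm of $\cK$.
\end{lem}

\begin{proof}
Choose pairwise orthogonal subspaces of $\cK$ isomorphic to $\C^2$ if $\K=\R,\C$, and to $\bH\otimes_\C\C^2$ if $\K=\bH$. Each carries a copy of $\su(2)$ in $\ff$. Let $t_1,t_2,\ldots$ be the elements $\mathrm{diag}(i,-i)$ of these copies.

For $x\in\ff(V)$, let $x'$ be a copy of $x$ on a subspace $V'\perp V$. Averaging $x-x'$ over $K_{V'}$ gives $x$, so that $\|x\|\le\|x-x'\|\le2\|x\|$. Moreover, $x-x'$ is conjugate to $\sum_{j=1}^ns_jt_j$. Here the $s_j$ are the singular values of $x$, where for $\K=\R$ each pair is counted once.

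The joint eigenvalues $\mu\in\Z^n$ of $-it_1,\dots,-it_n$ on $\cH$ form a set that is invariant under permutations and sign changes. Hence
\[ \Big\|\sum\nolimits_js_jt_j\Big\|=\max_\mu\sum\nolimits_js_j|\mu_j|,\quad\mbox{ with }\quad|\mu_j|\le\|t_1\|. \]
If the number of non-zero entries of $\mu$ is bounded independently of $n$, this is equivalent to $\max_js_j$. Otherwise there is, for every $n$, some $\mu$ with all entries non-zero, and the expression is equivalent to $\sum_js_j$.
\end{proof}

\begin{thm}\label{thm:discrete}
A factorial Lie algebra with an extremal tripotent has a block.
\end{thm}

\begin{proof}
Let $\fb$ be the weak closure of $\ff+i\R\1$. An ideal of $\fb$ with a non-scalar element does not commute with $\ff$, so it contains the simple ideal $\ff$. This gives the minimality of $\fb$.

If $\ff$ is compact simple, then all its derivations are inner and $\ff''$ is a factor, so $\fb$ is a block of type (C). Let therefore $\ff=\ff(\cK)$. Put $\fs:=\fu(\cK)$ in the first case of Lemma~\ref{lem:norm} and $\fs:=\fu_1(\cK)$ in the second.

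{\bf Step 1: $\fk=\fb+\fz_\fk(\fb)$ and $\fb/i\R\1\cong\fs/\fz(\fs)$.} For $z\in\fk$, the $\ff(V)$-module generated by $[\ff(V),z]$ is a finite dimensional subspace of $\ff$. Therefore
\[ z_V:=z-\int_{K_V}uzu^{-1}\,du \]
lies in $\ff$. We have $\|z_V\|\le2\|z\|$, and $z-z_V$ commutes with $\ff(V)$. By Lemma~\ref{lem:norm}, the net $(z_V)$ is also bounded in $\fs$. A subnet converges weakly on $\cH$ to some $z'\in\fb$, and weakly on $\cK$ to some $X\in\fs$ with $\|X\|_\fs\le C\|z\|$. Then $z$, $z'$ and $X$ induce the same derivation of $\ff$. In particular, $z-z'\in\fz_\fk(\fb)$.

Conversely, let $X\in\fs$. Let $x_V\in\ff$ be the compression of $X$ to $V$ minus a copy of this compression on some $V'\perp V$. This net is bounded in $\fs$, hence in $\fk$. For each $x\in\ff$ we eventually have $[x_V,x]=[X,x]$. So a weak cluster point in $\fb$ induces the same derivation of $\ff$ as $X$. The kernels of the actions of $\fb$ and $\fs$ on $\ff$ are $i\R\1$ and $\fz(\fs)$, and the asserted isomorphism follows.

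{\bf Step 2: The case $\fs=\fu(\cK)$.} As $B(\cK)\cong M_4(\R)\otimes B(\cK)$ and $M_4(\R)\cong\bH\otimes\bH$, we can write $B(\cK)=\bH\otimes R$ with an infinite dimensional real factor $R$. The subalgebra $\su(2)\otimes\1$ lifts to the central extension $\fb$ of $\fs/\fz(\fs)$. By Step 1, the lift $e$ of $E\otimes\1$ is a tripotent of $\fl$ with $\fl_1(e)=\{0\}$ and $A(e)\cong R_\sa$. Theorem~\ref{thm:graded} provides a block.

{\bf Step 3: The case $\fs=\fu_1(\cK)$.} It remains to show that the representation of $\ff$ on $\cH$ is standard. Let $k:=\|h_p\|$. For large $V$, the element $p$ is a long root vector of $\ff(V)_\C$. So every highest weight of $\ff(V)$ occurring in $\cH$ takes a value at most $k$ on the coroot of the highest root. It is therefore a sum of at most $k$ fundamental weights.

Let $S$ be the irreducible $\Cl(V)$-module. Every fundamental representation of $\ff(V)$ occurs in $S$ or in $S\otimes S$: for $\K=\R$ we have $S\otimes S\cong\Lambda(V_\C)$, and otherwise $S$ is the exterior algebra of the complex space $V$. Hence every irreducible $\ff(V)$-module in $\cH$ occurs in $(S\oplus\C)^{\otimes2k}$.

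Let $\iota_1,\dots,\iota_{2k}$ be the canonical embeddings of $\Cl(\cK)$ into $\mathcal C:=(\Cl(\cK)\oplus\C)^{\otimes2k}$, and put $\sigma(x):=\sum_i\iota_i(\spin x)$. We have shown that each element $D$ of the enveloping algebra of $\ff$ acts on $\cH$ with norm at most $\|\sigma(D)\|$. So $\sigma(x)\mapsto x$ extends to a representation of the unital $C^*$-algebra generated by $\sigma(\ff)$. This extends to a representation $\rho$ of $\mathcal C$ on a Hilbert space containing $\cH$ (\cite[2.10.2]{Di77}). Take $\rho_i:=\rho\circ\iota_i$ and note that $\ff$ is dense in $\fs^0$.
\end{proof}

\section{The continuous case}\label{sec:4}

In this section $\fk$ is factorial and not abelian, and $\fl$ has no extremal tripotent. Let $k\ge1$ be the smallest value of $\|h_e\|$ on non-zero tripotents (Theorem~\ref{thm:exist}), and let $\cT$ be the set of tripotents with $\|h_e\|=k$. By Remark~\ref{rem:weights}, $0\neq p\le e\in\cT$ implies $p\in\cT$.

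\begin{lem}\label{lem:contfactor}
For $e\in\cT$, the algebra $A(e)$ is a JBW-factor without minimal idempotents.
\end{lem}

\begin{proof}
A minimal idempotent would be an extremal tripotent. Suppose that $e=e_1+e_2$ with non-zero central idempotents. Then $\fl_{\eps_1+\eps_2}=\{0\}$, and by sign invariance none of $\pm\eps_1\pm\eps_2$ is a weight of $\fl$. In view of \eqref{eq:weights}, the subalgebras generated by $\fl_{\pm\eps_i}$ and $\fl_{\pm2\eps_i}$, for $i=1,2$, are commuting $*$-invariant ideals. Lemma~\ref{lem:factor} now gives $k=\|h_1\|+\|h_2\|=2k$, which is absurd.
\end{proof}

\begin{lem}\label{lem:zorn}
The ordered set $\cT$ has a maximal element.
\end{lem}

\begin{proof}
Let $(e_\alpha)$ be a chain in $\cT$ and $h_\alpha:=h_{e_\alpha}$. The net $(e_\alpha,h_\alpha)$ is bounded, because only the irreducible $\fsl_2$-modules of dimension at most $k+1$ occur in $\cH$. Let $(e,h)$ be a weak cluster point. By Remark~\ref{rem:weights}, $e-e_\alpha$ and $h-h_\alpha$ commute with $\fsl_2(e_\alpha)$. Thus $[e,e_\alpha^*]=h_\alpha$ and $[h,e_\alpha]=2e_\alpha$. In the limit we get $[e,e^*]=h$ and $[h,e]=2e$.

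Weak lower semicontinuity of the norm gives $\|h\|\le k$ and $\|\ad h|_\fl\|\le2$. So $e\in\cT$. The same relations show that each $e_\alpha$ is a selfadjoint idempotent of $J(e)$. Now Zorn's Lemma applies.
\end{proof}

The next proposition is the heart of the continuous case. A non-zero odd part allows us to rotate a piece of $e$ into a position where it commutes with $e$ and can be added to it.

\begin{prop}\label{prop:enlarge}
If $e\in\cT$ and $\fl_1(e)\ne\{0\}$, then $e$ is not maximal in $\cT$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:contfactor}, (R1) and (R2), we have $A(e)=R_\sa$, where $R=M_n(R_1)$ has no minimal projections and $n>\max(k,2)$. We use the notation of Remark~\ref{rem:sp} and put $q:=e-e_n$, so that $A(q)=(qRq)_\sa$.

The space $\fl_1(e)$ is the sum of the $\fl_{\eps_i}$. These are conjugate under permutations, so all spaces
\[ \fp_i:=\fk\cap(\fl_{\eps_i}+\fl_{-\eps_i}) \]
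are non-zero. By \eqref{eq:weights}, $\fp_i$ commutes with $\fm(e-e_i)$.

{\bf Step 1: A small representation.} Let $\fc$ be the centralizer of $\fsl_2(e_n)$ in $\fl$. It contains $\fm(q)$ and $\fp:=\fp_1+\dots+\fp_{n-1}$. Let $\gamma$ be its representation on the $(k-1)$-eigenspace $\cV$ of $h_n$. By \eqref{eq:weights}, $\cV=\cV_1\oplus\cV_0\oplus\cV_{-1}$ with respect to $h_q$.

Since $\|h_n\|=k$, the weight $k\eps_n$ occurs in $\cH$. Applying $E_{1n}\in\gl_n(\C)$, we see that $(k-1)\eps_n+\eps_1$ occurs as well. So $\cV_1\ne\{0\}$, and Lemma~\ref{lem:natural} applies. We identify $\cR:=\bH\otimes qRq$ with its faithful image on $\cV_1\oplus\cV_{-1}$. The projection $P_i:=\1\otimes e_i\in\cR$ is the support of $\gamma(h_i)$.

The $*$-invariant ideal $\ker\gamma$ of $\fc$ meets $J(q)$ trivially. By Lemma~\ref{lem:odd}, it also meets $\fl_1(q)$ trivially. Hence
\begin{equation}\label{eq:kernel}
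\ker\gamma\subseteq\fl_0(q).
\end{equation}

{\bf Step 2: $\fp$ is an $\cR$-module.} For $\xi\in\fp$ we have $\gamma(\xi)=v_\xi-v_\xi^*$ with an operator $v_\xi\colon\cV_0\to\cV_1\oplus\cV_{-1}$. By \eqref{eq:kernel}, the map $\xi\mapsto v_\xi$ is injective. Therefore $\xi\in\fp_i$ if and only if $v_\xi=P_iv_\xi$. For $z\in\fm(q)\cap\fk$, the operator $\gamma(z)$ vanishes on $\cV_0$, so that $v_{[z,\xi]}=\gamma(z)v_\xi$. By Lemma~\ref{lem:natural}, the set $\{v_\xi\colon\xi\in\fp\}$ is a left $\cR$-module.

Fix $0\ne\xi\in\fp_1$, put $v:=v_\xi$, and let $\eta\in\fp_2$ be determined by $v_\eta=E_{21}v$. Then $[\xi,\eta]$ lies in the sum of the spaces $\fl_{\pm\eps_1\pm\eps_2}$, which is contained in $\fm(q)$. On $\cV_1\oplus\cV_{-1}$ it acts as $E_{21}vv^*-vv^*E_{12}$, so this operator belongs to $\cR$. Multiplying by $E_{12}$ on the left and by $P_1$ on the right, we obtain $t:=vv^*\in\cR$.

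{\bf Step 3: A partial isometry.} Let $s\le P_1$ be a non-zero spectral projection of $t$ for an interval $[\delta,\infty[$ with $\delta>0$. By (R2), $s$ is a sum of four equivalent projections $s_1,\dots,s_4$ of $\cR$. Consider the supremum of the four projections $us_1u^*$, where $u$ runs through the standard basis of $\bH$. It commutes with $\bH$, so it has the form $\1\otimes g$ with an idempotent $0\ne g\le e_1$. By Kaplansky's formula it is equivalent to a subprojection of $s$.

Choose $c\in\cR$ with $cc^*=\1\otimes g$ and $c^*c\le s$. Then $w:=ct^{-1/2}sv$ is a partial isometry with $ww^*=\1\otimes g$. By Step 2, $w=v_\zeta$ for some $\zeta\in\fp_1$.

{\bf Step 4: The rotation.} Put $U:=\exp(\frac\pi2\zeta)$ and $f:=UgU^{-1}$. This is a non-zero tripotent of $\fl$ contained in $\fc$. On the range of $ww^*$, the operator $U$ agrees with $-w^*$, so it maps this range into $\cV_0$. Since $\gamma(g)=E\otimes g$ is supported in the range of $ww^*$, the operator $\gamma(f)$ is supported in $\cV_0$. Thus $[f,\fm(q)]\subseteq\ker\gamma$.

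By \eqref{eq:kernel}, we get $[h_q,f]\in\fl_0(q)$, hence $f\in\fl_0(q)$. Then $[f,J(q)]$ and $[f,J(q)^*]$ lie in $\fl_{\pm2}(q)\cap\ker\gamma=\{0\}$. So $f$ commutes with $\fm(e-e_n)$. It also commutes with $\fm(e-e_1)$, because $g$ and $U$ do. As $n\ge3$, these two algebras contain generators of $\fsp_{2n}(\C)$. Therefore $\fsl_2(f)$ commutes with $\fsp_{2n}(\C)$.

{\bf Step 5: $e+f\in\cT$.} The element $f+e-e_1=U(g+e-e_1)U^{-1}$ lies in $\cT$. The permutation matrices in $\mathrm{Sp}(n)$ fix $f$, so $f+e-e_j\in\cT$ for every $j$.

Let $(\nu,\mu)$ be a joint eigenvalue of $(h_f,h_1,\dots,h_n)$ on $\cH$. Since $|\mu|\le k<n$, some $\mu_j$ vanishes. Applying \eqref{eq:weights} to $f+e-e_j$ gives $|\nu|+|\mu|\le k$. On $\fl$, the same argument with $|\mu|\le2<n$ gives $|\nu|+|\mu|\le2$. By Remark~\ref{rem:weights}(b), $e+f$ is an element of $\cT$ strictly larger than $e$.
\end{proof}

\begin{thm}\label{thm:cont}
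A non-abelian factorial Lie algebra without extremal tripotents has a block.
\end{thm}

\begin{proof}
A maximal $e\in\cT$ satisfies $\fl_1(e)=\{0\}$ by Proposition~\ref{prop:enlarge}. By Lemma~\ref{lem:contfactor} and (R1), Theorem~\ref{thm:graded} applies to it.
\end{proof}

\section{The classification}\label{sec:5}

\begin{proof}[Proof of Theorem A]
For $x\in\fk$, the quotient norm $|x|$ modulo $i\R\1$ is half the diameter of $\Spec(x)$. By Lemma~\ref{lem:factor}, $|x+y|=|x|+|y|$ whenever $x$ lies in an ideal that commutes with $y$.

Choose a maximal family $(\fb_j)$ of pairwise commuting blocks, and let $\fc$ be the centralizer of their sum in $\fk$. For $x\in\fk$, pick $x_j\in\fb_j$ such that $x-x_j$ commutes with $\fb_j$. It is unique up to a scalar, and we normalize it by $\|x_j\|=|x_j|$. For every finite set $S$ of indices,
\[ |x|=\sum_{j\in S}|x_j|+\Big|x-\sum_{j\in S}x_j\Big|. \]
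Hence $\sum_jx_j$ converges absolutely, and $x-\sum_jx_j\in\fc$.

The weakly closed ideal $\fc$ is factorial. If it were not abelian, it would have a block by Theorems~\ref{thm:discrete} and \ref{thm:cont}. By the decomposition just obtained, this would also be a block of $\fk$, contradicting maximality. So $\fc=i\R\1$, and $|x|=\sum_j|x_j|$. This proves (i) and (ii) for the family $(\fb_j)$.

Finally, let $\fn\supseteq i\R\1$ be a weakly closed ideal containing a non-scalar element $x$. Then some $x_j$ is not scalar, so $[x,\fb_j]=[x_j,\fb_j]$ is a non-zero subspace of $\fn\cap\fb_j$. A non-zero commutator of bounded operators is never scalar, so $\fb_j\subseteq\fn$ by minimality. Therefore the $\fb_j$ are exactly the ideals $\fk_j$.
\end{proof}

\begin{proof}[Proof of Corollary B]
The weak closure $\fk$ of $\dd\pi(\g)+i\R\1$ is a Lie algebra because multiplication is separately weakly continuous. Since $G$ is connected, $\fk''=\pi(G)''$ is a factor. Apply Theorem~A and put $\varphi_j(x):=\Lambda_j^{-1}(\dd\pi(x)_j+i\R\1)$.

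Let $\mathfrak a\subseteq\fk_j$ be the weak closure of the space spanned by $i\1$ and the elements $\dd\pi(x)_j$. The estimate $\|x_j\|\le\|x\|$ and the Krein--\v Smulian Theorem show that $\mathfrak a+\fz_\fk(\fk_j)$ is weakly closed. It contains $\dd\pi(\g)+i\R\1$, so it equals $\fk$. Hence $\mathfrak a=\fk_j$.
\end{proof}

\begin{ex}\label{ex:all}
Every model occurs in Theorem~A. For type (C) this is clear. For type (W), let $\fu(R)+i\R\1$ act through the factor $R_\C$ if $R$ has center $\R$, and through $R$ itself if $R$ is a complex factor. For type (T), take an irreducible highest weight representation of $\ff(\cK)$ with highest weight $(\frac12,\frac12,\ldots)$ for $\K=\R$, with highest weight $(1,1,\ldots)$ for $\K=\bH$, and with a weight taking each of the values $0$ and $1$ infinitely often for $\K=\C$ (cf.\ \cite{Ne98}). In these cases the second alternative of Lemma~\ref{lem:norm} holds.

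Given any family of such examples, their tensor product with respect to unit vectors is again a factor representation. The given algebras are minimal weakly closed ideals in the weak closure of their sum. So every family of models occurs.
\end{ex}

\begin{rem}
(a) For a non-zero tripotent $e$, the element $d=ih_e\in\fk$ is non-central and elliptic, with $\Spec(\ad d)\subseteq\{0,\pm i,\pm2i\}$. By Theorem~\ref{thm:exist}, the spectral gap hypothesis of \cite[Sect.~3]{Ne13} can therefore be met by a non-central element for every bounded representation with non-abelian image, once $\dd\pi(\g)$ is replaced by its weak closure.

(b) Let $\pi$ be an irreducible semibounded representation of a Banach--Lie group, with $d$ as in the first paragraph of the introduction, and suppose that the centralizer $H$ of $d$ is connected. By \cite[Sect.~3]{Ne13}, $\pi$ is holomorphically induced from an irreducible bounded representation of $H$, and it is determined by that representation. Corollary~B describes all candidates for it. We do not decide here which of them are inducible.
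\end{rem}

\end{document}
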